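# Epimorphisms split in bounded cohomology, and cup products on free groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Amontova and Bucher proved that the classes of Δ-decomposable, Brooks and Rolli quasimorphisms annihilate the positive-degree bounded cohomology of a free group $F$. They asked whether the whole cup product $H^2_b(F)\times H^k_b(F)\to H^{k+2}_b(F)$ vanishes. We show that it is non-zero for every $k\ge2$. In fact $H_b^*(F)$ contains a free graded-commutative algebra on continuum many generators of degrees 2 and 3. We also show that a non-zero pullback of one of their classes to another non-abelian free group keeps the annihilation property exactly when the homomorphism is injective. The main tool is that every surjection of groups induces a split isometric injection in bounded cohomology in all degrees.

## 1. Introduction

All groups are discrete. We write $H^n_b(G)$ for bounded cohomology with trivial real coefficients, and $\overline H^n_b(G)$ for its quotient by the classes of zero seminorm. Let $F$ be a non-abelian free group.

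### Previously known results

Building on Bucher–Monod [BM] and Heuer [He], Amontova and Bucher proved the following.

**Theorem A** ([AB]). *If $\phi$ is a Δ-decomposable, Brooks or Rolli quasimorphism on $F$, then $[\delta\phi]\cup H^k_b(F)=0$ for all $k>0$.*

They present this as a step towards the following question, to which they expected a positive answer.

**Open Problem** ([AB]). *Is $\cup:H^2_b(F)\times H^k_b(F)\to H^{k+2}_b(F)$ trivial for all $k>0$?*

Further vanishing theorems are known:

- Fournier-Facio [FF] treats certain infinite sums of Brooks quasimorphisms.
- Brück, Fournier-Facio and Löh [BFL] treat median quasimorphisms.
- Hofmann [Ho] gives a uniform vanishing criterion.
- Frigerio and Milizia [FM] treat classes of differential forms.
- Bucher and Frigerio [BF] show that volume classes annihilate all classes of positive degree. These include infinite-dimensional subspaces of $H^2_b(F)$ and $H^3_b(F)$.

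To our knowledge, no non-zero product of two classes of positive degree in $H^*_b(F)$ was known.

The spaces $H^2_b(F)$ and $H^3_b(F)$ are infinite-dimensional [Br, So]. Non-vanishing in degree 4 was announced in a 2025 preprint of Kastenholz [Ka], which we do not use. The November 2026 paper [BF] still records degree 4 as open for hyperbolic surfaces.

Finally, a surjection of groups induces an injection on $H^2_b$ by Bouarich [Bo], and this injection is isometric by Huber [Hub]. Injectivity in all degrees is a well-known open question; see [MR, Example 4.1.2] and [CFLM, §4.3].

### New results

We first answer the question about surjections.

**Theorem 1.** *Let $\pi:\Gamma\to G$ be a surjective homomorphism and $V$ a dual Banach $G$-module. There is a norm non-increasing cochain map*
$$T:C^*_b(\Gamma;V)\to C^*_b(G;V)\qquad\text{with}\qquad T\circ\pi^*=\mathrm{id}.$$
*Hence $\pi^*:H^n_b(G;V)\to H^n_b(\Gamma;V)$ is injective and isometric for all $n$. For $V=\mathbb R$, the map $T$ preserves cup products.*

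So the bounded cohomology algebra of every $r$-generated group is a retract of $H_b^*(F_r)$. Also, quotients of boundedly acyclic groups are boundedly acyclic.

Let $\mathbb A$ be the free graded-commutative real algebra on $2^{\aleph_0}$ generators of degree 2 and $2^{\aleph_0}$ generators of degree 3.

**Theorem 2.** *Let $\Gamma$ be a non-abelian free group or, more generally, an acylindrically hyperbolic group. There is an embedding of graded algebras $\mathbb A\to H^*_b(\Gamma)$ under which every non-zero homogeneous element has positive seminorm. In particular:*

1. *the cup product $H^r_b(\Gamma)\times H^s_b(\Gamma)\to H_b^{r+s}(\Gamma)$ is non-zero for all $r,s\ge2$;*
2. *$\dim\overline H^n_b(\Gamma)\ge 2^{\aleph_0}$ for all $n\ge2$;*
3. *some class in $H^2_b(\Gamma)$ has all its cup powers non-zero.*

Since $H^1_b=0$, this settles the Open Problem: the product is trivial for $k=1$ and non-trivial for every $k\geq2$. Proposition 8 gives an explicit example for $k=2$.

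The last theorem strengthens Theorem A and shows exactly how far it extends under pullback. Theorem A is the case $\rho=\mathrm{id}$, $V=\mathbb R$.

**Theorem 3.** *Let $\phi$ be a Δ-decomposable, Brooks or Rolli quasimorphism on $F$. Let $\rho:\Gamma\to F$ be a homomorphism, and put $\alpha=\rho^*[\delta\phi]$.*

*(a) If $\rho$ is injective, then $\alpha\cup H^k_b(\Gamma;V)=0$ for all $k\ge1$ and all Banach $\Gamma$-modules $V$.*

*(b) Let $\Gamma$ be a non-abelian free group, or a finitely generated torsion-free acylindrically hyperbolic group. If $\rho$ is not injective and $\alpha\ne0$, then $\dim\big(\alpha\cup H^k_b(\Gamma)\big)\ge2^{\aleph_0}$ for all $k\ge2$.*

*For $\Gamma$ as in (b), the conclusion of (b) holds for every non-zero class, of any degree, that is pulled back along a non-injective homomorphism from $\Gamma$ to any group.*

The main contributions are Theorems 1, 2 and 3(b). Part (a) adapts a coning argument from [BF]. It is deduced from a characterization of the classes with this annihilation property (Proposition 9).

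## 2. Conventions

A Banach $G$-module is a real Banach space with a linear isometric $G$-action. A dual module is the dual $V=W^*$ of such a module, with the adjoint action.

Except in §6.1 we use the inhomogeneous complex $C^n_b(G;V)=\ell^\infty(G^n,V)$, with
$$\delta f(g_1,\dots,g_{n+1})=g_1f(g_2,\dots,g_{n+1})+\sum_{i=1}^n(-1)^if(g_1,\dots,g_ig_{i+1},\dots,g_{n+1})+(-1)^{n+1}f(g_1,\dots,g_n).$$
For real cochains of degrees $r$ and $s$,
$$(f\cup f')(g_1,\dots,g_{r+s})=f(g_1,\dots,g_r)\,f'(g_{r+1},\dots,g_{r+s}).$$

We use the following standard facts.

- The algebra $H_b^*(G)$ is graded-commutative, and $\|\alpha\cup\beta\|\le\|\alpha\|\|\beta\|$.
- Each $\overline H^n_b(G)$ is a Banach space.
- Every class has a *normalized* bounded representative, that is, one which vanishes whenever some $g_i=1$. Indeed, the inhomogeneous form of an alternating homogeneous representative is normalized.

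## 3. Proof of Theorem 1

A surjection of groups need not have a homomorphic section. We show that it always has one if we allow its values to be means.

A *mean* on $\Gamma$ is a positive linear functional $\mu$ on $\ell^\infty(\Gamma)$ with $\mu(1)=1$. No invariance is required. We write $\mu(f)=\int f\,d\mu$. The means form a weak-\* compact convex set. Define their convolution by
$$\int f\,d(\mu\nu)=\int\Big(\int f(xy)\,d\nu(y)\Big)d\mu(x).\tag{1}$$

Convolution is associative, since both $(\lambda\mu)\nu$ and $\lambda(\mu\nu)$ send $f$ to $\iiint f(xyz)\,d\nu(z)\,d\mu(y)\,d\lambda(x)$. For fixed $\nu$, the map $\mu\mapsto\mu\nu$ is affine and weak-\* continuous. We never use continuity in $\nu$, and we never interchange two integrals.

For $g\in G$, let $M_g$ be the set of means that take the value 1 on the indicator function of $\pi^{-1}(g)$. This set is compact and convex, and it is non-empty because $\pi$ is onto. For $\mu\in M_g$, the integral $\int f\,d\mu$ depends only on the restriction of $f$ to $\pi^{-1}(g)$. It follows from (1) that
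$$M_gM_h\subseteq M_{gh}.$$
In particular $S=M_1$ is a semigroup. Its identity is the point mass at $1\in\Gamma$.

The next lemma is a known property of compact convex semigroups; see Marrakchi [Mar, Theorem 2.6]. We include a proof.

**Lemma 4.** *There is $e\in S$ with $ese=e$ for all $s\in S$. In particular $e^2=e$.*

*Proof.* By compactness and Zorn's lemma, there is a minimal non-empty closed convex subset $L\subseteq S$ with $SL\subseteq L$.

Fix $\nu\in L$ and put $L_\nu=\{\mu\in L:\mu\nu=\mu\}$. This set is closed and convex, and $SL_\nu\subseteq L_\nu$ by associativity. The averages $\mu_m=\frac1m(\nu+\dots+\nu^m)$ lie in $L$ and satisfy $\|\mu_m\nu-\mu_m\|\le2/m$. Any weak-\* cluster point of $(\mu_m)$ therefore lies in $L_\nu$, so $L_\nu\neq\emptyset$. By minimality, $L_\nu=L$.

Thus $\mu\nu=\mu$ for all $\mu,\nu\in L$. Choose any $e\in L$. For $s\in S$ we have $se\in L$, and hence $e(se)=e$. ∎

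**Proposition 5.** *There are means $\mu_g\in M_g$, for $g\in G$, such that $\mu_g\mu_h=\mu_{gh}$ for all $g,h\in G$.*

*Proof.* Put $E_g=eM_ge$, a non-empty subset of $M_g$. Then $E_gE_h\subseteq E_{gh}$. By Lemma 4 we have $E_1=\{e\}$, and $e\mu=\mu e=\mu$ for all $\mu\in E_g$.

Let $\mu,\mu'\in E_g$, and choose $\nu\in E_{g^{-1}}$. Both $\mu\nu$ and $\nu\mu'$ lie in $E_1$, so both equal $e$. Hence
$$\mu=\mu(\nu\mu')=(\mu\nu)\mu'=\mu'.$$
So $E_g$ has exactly one element $\mu_g$. The inclusion $E_gE_h\subseteq E_{gh}$ gives the claim. ∎

*Proof of Theorem 1.* Let $V=W^*$. For a bounded function $f:\Gamma\to V$ and a mean $\mu$, define $\int f\,d\mu\in V$ by
$$\Big\langle\int f\,d\mu,\,w\Big\rangle=\int\langle f(x),w\rangle\,d\mu(x)\qquad(w\in W).$$
This integral is linear and norm non-increasing, fixes constants, and satisfies (1). It commutes with the action of $G$ on $V$, because $G$ acts by adjoint operators.

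Let $T$ be the identity in degree 0. For $f\in C^n_b(\Gamma;V)$ put
$$Tf(g_1,\dots,g_n)=\int\!\cdots\!\int f(x_1,\dots,x_n)\,d\mu_{g_n}(x_n)\cdots d\mu_{g_1}(x_1).$$
Here $x_n$ is integrated first and $x_1$ last. Clearly $\|Tf\|_\infty\le\|f\|_\infty$. Since $\mu_g\in M_g$, we have $T\pi^*=\mathrm{id}$.

To compute $T\delta f(g_1,\dots,g_{n+1})$, we integrate each term of $\delta f(x_1,\dots,x_{n+1})$.

- The term $\pi(x_1)f(x_2,\dots,x_{n+1})$ gives
$$\int\pi(x_1)\,Tf(g_2,\dots,g_{n+1})\,d\mu_{g_1}(x_1)=g_1\,Tf(g_2,\dots,g_{n+1}).$$
- In the term $f(x_1,\dots,x_ix_{i+1},\dots,x_{n+1})$, fix $x_1,\dots,x_{i-1}$ and integrate out $x_{n+1},\dots,x_{i+2}$. The result is a bounded function of the product $x_ix_{i+1}$. By (1), the next two integrations amount to one integration against $\mu_{g_i}\mu_{g_{i+1}}=\mu_{g_ig_{i+1}}$. So this term gives $Tf(g_1,\dots,g_ig_{i+1},\dots,g_{n+1})$.
- The term $f(x_1,\dots,x_n)$ does not depend on $x_{n+1}$, and gives $Tf(g_1,\dots,g_n)$.

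Hence $T\delta=\delta T$. In cohomology, $T$ is a left inverse of $\pi^*$, and
$$\|\alpha\|=\|T\pi^*\alpha\|\le\|\pi^*\alpha\|\le\|\alpha\|.$$

Finally, for real cochains the two factors of $f\cup f'$ depend on disjoint sets of variables. Linearity of the integrals gives $T(f\cup f')=Tf\cup Tf'$. ∎

## 4. Detecting cross products

For $\alpha\in H^r_b(G)$ and $\beta\in H^s_b(K)$, write
$$\alpha\times\beta=\mathrm{pr}_G^*\alpha\cup\mathrm{pr}_K^*\beta\in H_b^{r+s}(G\times K).$$
Cross products are a standard source of non-zero bounded classes; see [Lö]. We need the following form of the slant product.

**Lemma 6.** *Let $\beta\in H^q_b(K)$, $q\geq1$, have positive seminorm. There are linear maps $\sigma_\beta:H^n_b(G\times K)\to H_b^{n-q}(G)$, bounded for the seminorms, such that for all homogeneous classes $\alpha$ on $G$ and $\beta'$ on $K$,*
$$\sigma_\beta(\alpha\times\beta)=\alpha,\qquad \sigma_\beta(\alpha\times\beta')=0\quad\text{if }\deg\beta'\ne q.$$
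*In particular, $\alpha\neq0$ implies $\alpha\times\beta\ne0$, and $\|\alpha\|>0$ implies $\|\alpha\times\beta\|>0$.*

*Proof.* By the Hahn–Banach theorem, there is a bounded functional $\ell$ on $C^q_b(K)$ that vanishes on $\delta C_b^{q-1}(K)$ and equals 1 on the representatives of $\beta$.

For $f\in C_b^{i+j}(G\times K)$, define $\nabla_{i,j}f\in\ell^\infty(G^i\times K^j)$ as follows. Its value at $(g_1,\dots,g_i;k_1,\dots,k_j)$ is the signed sum of the values of $f$ on all shuffles of $((g_1,1),\dots,(g_i,1))$ with $((1,k_1),\dots,(1,k_j))$. The Eilenberg–Mac Lane shuffle map is a chain map [Mac, VIII.8], which means that
$$\nabla_{i,j}\,\delta f=\delta_G\nabla_{i-1,j}f+(-1)^i\delta_K\nabla_{i,j-1}f.$$
Terms with a negative index are zero.

For $f$ of degree $n\ge q$, put
$$(\sigma_\beta f)(\mathbf g)=\ell\big(\nabla_{n-q,q}f(\mathbf g;\,\cdot\,)\big),$$
and put $\sigma_\beta=0$ in lower degrees. This operator has norm at most $\binom nq\|\ell\|$. It commutes with $\delta$, because $\ell$ kills the $\delta_K$ term.

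Let $a$ and $b$ be normalized cocycles on $G$ and $K$, of degrees $r$ and $s$. The cochain $a\times b$ vanishes on a shuffle unless the first $r$ entries come from $G$ and the last $s$ come from $K$. Hence $\nabla_{r,s}(a\times b)(\mathbf g;\mathbf k)=a(\mathbf g)b(\mathbf k)$, and $\nabla_{i,j}(a\times b)=0$ for $(i,j)\neq(r,s)$. Both formulas follow. ∎

Composing these maps, one factor at a time, gives the following.

**Corollary 7.** *For $1\le i\le m$, let $\alpha_i\in H_b^{d_i}(G_i)$ have positive seminorm, with $d_i\ge1$. Put $n=\sum d_i$. There is a linear functional $\Phi$ on $H^n_b(G_1\times\dots\times G_m)$, bounded for the seminorm, such that whenever $\sum k_id_i=n$,*
$$\Phi(\alpha_1^{k_1}\times\dots\times\alpha_m^{k_m})=\begin{cases}1&\text{if }k_1=\dots=k_m=1,\\0&\text{otherwise.}\end{cases}$$

## 5. Non-zero products

### 5.1. An explicit example

Let $F_2=\langle a,b\rangle$. For an odd prime $p$, let $G_p=\langle a,b\mid a^p,b^p\rangle$, with quotient map $\pi_p:F_2\to G_p$. For a finite set $P$ of odd primes, consider
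$$\pi_P=(\pi_p)_{p\in P}:F_2\longrightarrow G_P=\prod_{p\in P}G_p.$$
This map is surjective. Indeed, given $p\in P$, choose an integer $m\equiv1 \pmod p$ that is divisible by the other primes in $P$. Then $\pi_P(a^m)$ and $\pi_P(b^m)$ generate the factor $G_p$.

Write $g\in G_p=\mathbb Z/p*\mathbb Z/p$ in free-product normal form. Let $\psi_p(g)$ be the number of syllables equal to $a$ or $b$, minus the number equal to $a^{-1}$ or $b^{-1}$. This is an instance of Rolli's construction [Ro]. When two normal forms are multiplied, cancelling syllables contribute opposite amounts, and at most one further pair of syllables merges. Hence $\|\delta\psi_p\|_\infty\le3$.

We claim that
$$\|[\delta\psi_p]\|\ge\tfrac12.\tag{2}$$
Every bounded representative of this class has the form $\delta u$ with $u-\psi_p$ bounded. Put $D=\|\delta u\|_\infty$. Then $|u(g^n)-nu(g)|\le(n-1)D$ for all $g$ and all $n\geq 1$. The elements $a$ and $b$ have finite order, while $\psi_p((ab)^n)=2n$. Dividing by $n$ and letting $n\to\infty$ gives
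$$|u(a)|\le D,\qquad|u(b)|\le D,\qquad|u(ab)-2|\le D.$$
Also $|u(ab)-u(a)-u(b)|\le D$. Therefore $2\le4D$, which proves (2).

**Proposition 8.** *The quasimorphisms $\phi_3=\psi_3\circ\pi_3$ and $\phi_5=\psi_5\circ\pi_5$ on $F_2$ satisfy*
$$[\delta\phi_3]\cup[\delta\phi_5]\ne0\quad\text{in }\overline H^4_b(F_2).$$

*Proof.* This class is $\pi_{\{3,5\}}^*([\delta\psi_3]\times[\delta\psi_5])$. Apply (2), Lemma 6 and Theorem 1. ∎

### 5.2. Proof of Theorem 2

We use two known facts about an acylindrically hyperbolic group $\Gamma$.

**(F1)** $\overline H^3_b(\Gamma)\ne0$ [FPS, Corollary 3].

**(F2)** There is a subgroup $F_2\le\Gamma$ such that the restriction $H^n_b(\Gamma)\to H^n_b(F_2)$ is onto for all $n\ge2$.

To see (F2), recall that $\Gamma$ contains a hyperbolically embedded subgroup $F_2\times K$ with $K$ finite ([Os, Theorem 1.2] and [DGO, Theorem 6.14]). By [FPS, Corollary 2], a bounded class of degree $n\ge2$ on a hyperbolically embedded subgroup extends to $\Gamma$ if its image in ordinary cohomology is zero. This applies to every class pulled back from $F_2$ to $F_2\times K$, since $H^n(F_2;\mathbb R)=0$.

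It suffices to prove the theorem for $F_2$. Given the embedding for $F_2$, lift the images of the generators of $\mathbb A$ to $H_b^*(\Gamma)$ using (F2). The resulting map $\mathbb A\to H_b^*(\Gamma)$ has the required property, because restriction is an algebra homomorphism that does not increase seminorms.

**The generators.** Partition the odd primes into two infinite sets $\mathcal P_2$ and $\mathcal P_3$. For $p\in\mathcal P_d$, choose $\alpha_p\in H^d_b(G_p)$ of seminorm 1. For $d=2$ this is possible by (2). For $d=3$ it is possible by (F1), since $G_p$ is non-elementary hyperbolic.

For $d=2,3$, choose a family $\mathcal A_d$ of $2^{\aleph_0}$ infinite subsets of $\mathcal P_d$ with pairwise finite intersections. For example, identify $\mathcal P_d$ with the vertices of the rooted binary tree and take the infinite branches. For $A\in\mathcal A_d$ put
$$x_A=\sum_{p\in A}2^{-p}\,\pi_p^*\alpha_p\in\overline H^d_b(F_2).$$
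The series converges absolutely in this Banach space.

We show that no non-zero homogeneous graded-commutative polynomial in the $x_A$ vanishes in $\overline H_b^*(F_2)$. Any lifts of the $x_A$ to $H^*_b(F_2)$ then give the embedding.

**Independence.** Let $A_1,\dots,A_r\in\mathcal A_2\cup\mathcal A_3$ be distinct. Let
$$Q=\sum_{\mathbf m}c_{\mathbf m}X_1^{m_1}\cdots X_r^{m_r}$$
be non-zero and homogeneous of positive degree. Here $\deg X_i=\deg x_{A_i}$, and $m_i\le1$ when this degree is 3. Fix $\mathbf m$ with $c_{\mathbf m}\ne0$. Choose sets
$$S_i\subseteq A_i\setminus\bigcup_{j\ne i}A_j\quad\text{with }|S_i|=m_i,$$
and put $S=\bigcup_i S_i$.

For a finite set $P\supseteq S$ of odd primes, regard each $\alpha_p$ with $p\in P$ as a class on $G_P$ via the projection. Put
$$y_i^P=\sum_{p\in A_i\cap P}2^{-p}\alpha_p,\qquad z_P=Q(y_1^P,\dots,y_r^P)\in H_b^*(G_P).$$

First take $P=S$, so that $A_i\cap S=S_i$. Let $\Phi$ be the functional of Corollary 7 for the classes $(\alpha_p)_{p\in S}$. A monomial of $Q$ with exponent $\mathbf m'$ expands into products having exactly $m'_i$ factors indexed by $S_i$. So $\Phi$ kills it unless $\mathbf m'=\mathbf m$.

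In the monomial with exponent $\mathbf m$, exactly $\prod_i m_i!$ terms use each $\alpha_p$ once. These terms are equal, since $m_i\geq2$ occurs only for variables of even degree. Thus
$$\Phi(z_S)=\pm\,c_{\mathbf m}\prod_i m_i!\prod_{p\in S}2^{-p}\ne0,$$
and so $\|z_S\|>0$.

For general $P\supseteq S$, restriction to $G_S\le G_P$ kills $\alpha_p$ for $p\notin S$. It therefore sends $z_P$ to $z_S$. By the isometry statement in Theorem 1,
$$\|Q(\pi_P^*y_1^P,\dots,\pi_P^*y^P_r)\|=\|z_P\|\ge\|z_S\|.$$
As $P$ exhausts the odd primes, $\pi_P^*y_i^P\to x_{A_i}$. By continuity of the cup product,
$$\|Q(x_{A_1},\dots,x_{A_r})\|\ge\|z_S\|>0.$$

This gives the embedding. Statements 1–3 follow by taking monomials, since every integer $n\ge2$ is a sum of 2's and 3's. ∎

## 6. Proof of Theorem 3

### 6.1. Injective homomorphisms

In this subsection, an $n$-cochain is an equivariant map $G^{n+1}\to V$, with the usual homogeneous coboundary. Let $\mathbf 1_x\in\ell^1(G)$ be the point mass at $x$. Let $\varepsilon:\ell^1(G)\to\mathbb R$ be summation, and put $\ell^1_0(G)=\ker\varepsilon$.

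**Proposition 9.** *For any group $G$ and any $\alpha\in H^r_b(G)$, the following are equivalent.*

1. *$\alpha$ lies in the image of $\varepsilon_*:H^r_b(G;\ell^1(G))\to H^r_b(G)$.*
2. *$\alpha|_\Lambda\cup H^k_b(\Lambda;V)=0$ for all subgroups $\Lambda\le G$, all Banach $\Lambda$-modules $V$ and all $k\ge1$.*
3. *$\alpha\cup H^1_b(G;\ell^1_0(G))=0$.*

*Proof.* (1)⇒(2). We adapt the coning argument used for volume classes in [BF, §4]. Let $c$ be a bounded $\ell^1(G)$-valued cocycle with $[\varepsilon c]=\alpha$, and let $c_t$ be its coordinate at $t\in G$. Each $c_t$ satisfies the cocycle identity, and $c_{gt}(g\mathbf x)=c_t(\mathbf x)$.

Using a transversal, choose $\tau:G\to\Lambda$ with $\tau(ht)=h\tau(t)$ for all $h\in\Lambda$. Let $\omega:\Lambda^{k+1}\to V$ be a bounded cocycle, and put
$$\omega_t(y_1,\dots,y_k)=\omega(\tau(t),y_1,\dots,y_k).$$
The cocycle identity for $\omega$ gives $\delta\omega_t=\omega$. On $\Lambda^{r+k}$ define
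$$B(x_0,\dots,x_{r+k-1})=\sum_{t\in G}c_t(x_0,\dots,x_r)\,\omega_t(x_r,\dots,x_{r+k-1}).$$
The sum converges absolutely, and $\|B\|_\infty\le\|c\|_\infty\|\omega\|_\infty$. The substitution $t\mapsto ht$ shows that $B$ is $\Lambda$-equivariant. By the Leibniz rule,
$$\delta B=(-1)^r(\varepsilon c)|_\Lambda\cup\omega.$$

(2)⇒(3) is immediate.

(3)⇒(1). Let $a$ be a bounded cocycle representing $\alpha$. Let $D$ be the $\ell^1(G)$-valued 0-cochain $D(x)=\mathbf 1_x$. Then $\delta D$ is a bounded $\ell^1_0(G)$-valued cocycle. By (3), $a\cup\delta D=\delta B$ for some bounded $\ell^1_0(G)$-valued cochain $B$. So $c=a\cup D-(-1)^rB$ is a bounded cocycle with $\varepsilon c=a$. ∎

*Proof of Theorem 3(a).* It suffices to find an equivariant map $m:F\times F\to\ell^1(F)$ such that $\varepsilon m(x,y)=\phi(x^{-1}y)$ and $\delta m$ is bounded. Then $[\delta\phi]=\varepsilon_*[\delta m]$, and Proposition 9 applies with $\Lambda=\rho(\Gamma)$.

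*Brooks quasimorphisms.* Let $w$ be a reduced word of length $L\ge1$. Let $\chi_w$ equal $1$ at $w$, $-1$ at $w^{-1}$, and $0$ elsewhere. If $x=v_0,\dots,v_n=y$ is the geodesic in the Cayley tree, then by definition
$$\phi_w(x^{-1}y)=\sum_{j=0}^{n-L}\chi_w(v_j^{-1}v_{j+L}).$$
Put
$$m(x,y)=\tfrac12\sum_{j=0}^{n-L}\chi_w(v_j^{-1}v_{j+L})\,(\mathbf 1_{v_j}+\mathbf 1_{v_{j+L}}).$$
Reversing a segment changes the sign of its contribution. So in $\delta m(x,y,z)$, all segments that lie in one leg of the tripod spanned by $x,y,z$ cancel. At most $L-1$ segments remain on each side. Hence $\|\delta m\|_\infty\le3(L-1)$.

*Δ-decomposable quasimorphisms.* We recall the properties we need from [He, AB]. A Δ-decomposition assigns to each $g\in F$ a sequence of pieces $\Delta(g)=(g_1,\dots,g_n)$ with product $g$, such that $\Delta(g^{-1})=(g_n^{-1},\dots,g_1^{-1})$. There is a constant $R$ such that for all $g,h$ one can write
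$$\begin{aligned}\Delta(g)&=\Delta(c_1^{-1})\Delta(r_1)\Delta(c_2),\\ \Delta(h)&=\Delta(c_2^{-1})\Delta(r_2)\Delta(c_3),\\ \Delta(gh)&=\Delta(c_1^{-1})\Delta(r_3^{-1})\Delta(c_3),\end{aligned}$$
where each $\Delta(r_i)$ has at most $R$ pieces. The quasimorphism is $\phi(g)=\sum_j\lambda(g_j)$, for a bounded function $\lambda$ on pieces with $\lambda(s^{-1})=-\lambda(s)$.

Let $\Delta(x^{-1}y)=(g_1,\dots,g_n)$ and $v_j=xg_1\cdots g_j$. Put
$$m(x,y)=\tfrac12\sum_{j=1}^n\lambda(g_j)\,(\mathbf 1_{v_{j-1}}+\mathbf 1_{v_j}).$$
Consider $m(x,xg)+m(xg,xgh)-m(x,xgh)$. The two $c_1$-parts both start at $x$, so they cancel. The two $c_3$-parts both end at $xgh$, so they cancel. The two $c_2$-parts traverse the same path in opposite directions, so they cancel too. Hence $\|\delta m\|_\infty\le3R\|\lambda\|_\infty$.

Rolli quasimorphisms are Δ-decomposable [He, AB], so this covers all three cases. ∎

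### 6.2. Non-injective homomorphisms

We use the following part of Hull's small cancellation theorem [Hul, Theorem 1.5].

**(F3)** Suppose that $\Gamma$ acts acylindrically on a hyperbolic Cayley graph of $\Gamma$, taken with respect to a possibly infinite generating set. Let $N\le\Gamma$ act non-elementarily on this graph and normalize no non-trivial finite subgroup of $\Gamma$. Then for any $t_1,\dots,t_m\in\Gamma$ there is a surjection $\theta:\Gamma\to K$ onto an acylindrically hyperbolic group, with $\theta(t_i)\in\theta(N)$ for all $i$.

**Lemma 10.** *Let $\Gamma$ be as in Theorem 3(b), and let $N\neq1$ be a normal subgroup. There is a homomorphism $\theta:\Gamma\to K$ with $K$ acylindrically hyperbolic and $\theta(N)=K$.*

*Proof.* Suppose first that $\Gamma$ is finitely generated. It has a hyperbolic Cayley graph on which it acts acylindrically and non-elementarily [Os, Theorem 1.2]. Every infinite normal subgroup also acts non-elementarily [Os, Lemma 7.1]. Since $\Gamma$ is torsion-free, $N$ is infinite and $\Gamma$ has no non-trivial finite subgroups. Apply (F3) to a finite generating set $t_1,\dots,t_m$.

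If $\Gamma$ is free of infinite rank, choose a non-abelian free factor $\Gamma_0$ of finite rank with $N\cap\Gamma_0\ne1$. Apply the first case to $N\cap\Gamma_0\trianglelefteq\Gamma_0$, and precompose with a retraction $\Gamma\to\Gamma_0$. ∎

*Proof of Theorem 3(b) and of the final assertion of Theorem 3.* Let $0\neq\alpha\in H^r_b(\Gamma)$ be pulled back along a homomorphism with kernel $N\ne1$. Let $\pi:\Gamma\to G=\Gamma/N$ be the quotient map. Then $\alpha=\pi^*\alpha_0$ for some non-zero $\alpha_0\in H^r_b(G)$.

Take $\theta:\Gamma\to K$ from Lemma 10. The image of $(\pi,\theta):\Gamma\to G\times K$ contains $1\times K$ and projects onto $G$. So $(\pi,\theta)$ is surjective.

Fix $k\ge2$. By Theorem 2, there is a subspace $U\subseteq H^k_b(K)$ of dimension $2^{\aleph_0}$ whose non-zero elements have positive seminorm. For $0\ne\beta\in U$, Lemma 6 gives $\alpha_0\times\beta\ne0$. By Theorem 1,
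$$\alpha\cup\theta^*\beta=(\pi,\theta)^*(\alpha_0\times\beta)\ne0.$$
Thus $\beta\mapsto\alpha\cup\theta^*\beta$ embeds $U$ in $\alpha\cup H^k_b(\Gamma)$. ∎

## References

- [AB] S. Amontova, M. Bucher, *Trivial cup products in bounded cohomology of the free group via aligned chains*, Forum Math. 34 (2022), 933–943.
- [Bo] A. Bouarich, *Suites exactes en cohomologie bornée réelle des groupes discrets*, C. R. Acad. Sci. Paris 320 (1995).
- [Br] R. Brooks, *Some remarks on bounded cohomology*, Ann. of Math. Stud. 97 (1981).
- [BFL] B. Brück, F. Fournier-Facio, C. Löh, *Median quasimorphisms on CAT(0) cube complexes and their cup products*, arXiv:2209.05811.
- [BF] M. Bucher, R. Frigerio, *Cup products with volume classes in bounded cohomology*, arXiv:2611.32555.
- [BM] M. Bucher, N. Monod, *The cup product of Brooks quasimorphisms*, Forum Math. 30 (2018).
- [CFLM] C. Campagnolo, F. Fournier-Facio, Y. Lodha, M. Moraschini, *An algebraic criterion for the vanishing of bounded cohomology*, arXiv:2311.16259.
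- [DGO] F. Dahmani, V. Guirardel, D. Osin, *Hyperbolically embedded subgroups and rotating families in groups acting on hyperbolic spaces*, Mem. Amer. Math. Soc. 245 (2017).
- [FF] F. Fournier-Facio, *Infinite sums of Brooks quasimorphisms and cup products in bounded cohomology*, arXiv:2002.10323.
- [FM] R. Frigerio, F. Milizia, *On the cup product of De Rham classes in bounded cohomology*, arXiv:2607.03264.
- [FPS] R. Frigerio, M. B. Pozzetti, A. Sisto, *Extending higher dimensional quasi-cocycles*, J. Topol. 8 (2015). Numbering as in arXiv:1311.7633.
- [He] N. Heuer, *Cup product in bounded cohomology of the free group*, arXiv:1710.03193.
- [Ho] F. Hofmann, *A vanishing criterion for cup products and Massey products in bounded cohomology*, arXiv:2407.17034.
- [Hub] T. Huber, *Rotation quasimorphisms for surfaces*, Ph.D. thesis, ETH Zürich.
- [Hul] M. Hull, *Small cancellation in acylindrically hyperbolic groups*, Groups Geom. Dyn. 10 (2016).
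- [Ka] T. Kastenholz, *Non-vanishing of the fourth bounded cohomology of free groups and codimension-two subspaces*, preprint, 2025.
- [Lö] C. Löh, *A note on bounded-cohomological dimension of discrete groups*, J. Math. Soc. Japan 69 (2017).
- [Mac] S. Mac Lane, *Homology*, Springer, 1963.
- [Mar] A. Marrakchi, *On the weak relative Dixmier property*, arXiv:1907.00615.
- [MR] M. Moraschini, G. Raptis, *Amenability and acyclicity in bounded cohomology theory*, arXiv:2105.02821.
- [Os] D. Osin, *Acylindrically hyperbolic groups*, Trans. Amer. Math. Soc. 368 (2016).
- [Ro] P. Rolli, *Quasi-morphisms on free groups*, preprint, 2009.
- [So] T. Soma, *Bounded cohomology and topologically tame Kleinian groups*, Duke Math. J. 88 (1997).
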